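\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\boldsymbol{\Gamma}}
\newcommand{\Gc}{\check{\boldsymbol{\Gamma}}}
\newcommand{\D}{\boldsymbol{\Delta}}
\newcommand{\La}{\boldsymbol{\Lambda}}
\newcommand{\boldpi}[1]{\boldsymbol{\Pi}^1_{#1}}
\newcommand{\Lim}{\mathrm{Lim}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\res}{\!\upharpoonright\!}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ot}{ot}

\begin{document}

\title{Measures beyond the projective hierarchy:\\ the hierarchies of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

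\begin{abstract}
Assuming AD+DC, we prove the Kechris-Martin theorem and the strong partition property at every odd level of every scaled projective-like hierarchy of type I. The proof uses neither descriptions nor mice.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Under the axiom of determinacy, much of the theory of $\boldpi{1}$ and $\omega_1$ reappears at higher pointclasses. We work in ZF+DC+AD throughout. Let $\G$ be a nonselfdual pointclass with the scale property, closed under $\forall^{\R}$ and finite unions. Let $\D=\G\cap\Gc$, and let $\delta$ be the supremum of the lengths of the prewellorderings in $\D$. Zhu \cite[Section 1]{zhu} asks the following two questions as goals for a theory that reaches past the projective sets. The first is Problem 19 of \cite{aim}.

\begin{question}\label{q:main}
Is $\G$ closed under wellordered unions of length less than $\delta$? Does $\delta\to(\delta)^{\delta}$ hold?
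\end{question}

The known positive answers include:
\begin{enumerate}
\item ($\boldpi{1}$) Martin proved $\omega_1\to(\omega_1)^{\omega_1}$.
\item ($\boldpi{3}$) Closure under unions is the Kechris-Martin theorem \cite{km}. Kunen analyzed the measures on $\aleph_\omega$ and obtained the weak partition property of $\boldsymbol{\delta}^1_3$ (cf.\ \cite{solovay}).
\item ($\boldpi{2n+1}$) Both answers are positive by Jackson's theory of descriptions \cite{jproj,jdelta5,jhandbook}. An extension to an initial part of $L(\R)$ is announced in \cite{jfine}. The series beginning with \cite{zhu} recasts the projective theory in terms of mice and indiscernibles.
\item ($\D$ closed under real quantifiers) Both answers are positive by the coding lemma and its uniform version (cf.\ \cite{kkmw}).
\end{enumerate}
The methods in item 3 start at $\omega_1$ and keep an explicit list of the measures met on the way up. No such list is known above an inductive-like pointclass. Sargsyan \cite{sargsyan} suggests inner model theory as a route to the general case. Jackson, Sargsyan and Steel \cite{jss} point to a related gap: their work on Suslin cardinals and cutpoints lacks bounds for ultrapowers at the higher levels of projective-like hierarchies.

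We show that the induction runs without the list. Call a pointclass $\La$ a \emph{base} if it contains the open sets, is closed under complements, finite unions and real quantifiers, has a Wadge cofinal $\omega$-sequence, and every set in it has a scale each of whose norms is in $\La$. The hierarchy over a base is a scaled projective-like hierarchy of type I. There is one at every limit of Suslin cardinals of countable cofinality. There is also one at the least Suslin cardinal above the ordinal of each scaled inductive-like pointclass (cf.\ \cite[Section 3]{jhandbook}).

\begin{theorem}\label{thm:main}
Let $\G_0$ be $\boldpi{1}$, or $\forall^{\R}(\bigcup_\omega\La)$ for a base $\La$. Let $\G_{n+1}=\forall^{\R}\exists^{\R}\G_n$, and let $\delta_n=\kappa_n^+$ be the ordinal of $\G_n$. Then for every $n$:
\begin{enumerate}
\item $\G_n$ is closed under unions of length less than $\delta_n$.
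\item $\delta_n\to(\delta_n)^{\delta_n}$.
\item There are exactly $\kappa_n$ measures on $\kappa_n$, and $\delta_n$ is closed under their ultrapower maps.
\item $j_\nu(\delta_n)<\kappa_{n+1}$ for every measure $\nu$ on $\delta_n$, and these ordinals are cofinal in $\kappa_{n+1}$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the cardinals below $\kappa_0$, and we do not assume $V=L(\R)$. The case $\G_0=\boldpi{1}$ gives a short proof of Jackson's theorem that every $\boldsymbol{\delta}^1_{2n+1}$ has the strong partition property.

We isolate a property of pointclasses called goodness, and prove that it passes from $\G$ to $\forall^{\R}\exists^{\R}\G$ (Theorem~\ref{thm:step}). The alternation between partition properties and analyses of measures is that of Kunen and Jackson. The difference is that we count the types of ordinals in an ultrapower without classifying them. The normal functions on $\delta$ act on every ultrapower of $\delta$. The main step, Lemma~\ref{lem:tame}, shows that fewer than $\delta$ orbits cover the tuples that we need.

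Theorem~\ref{thm:main} does not settle Question~\ref{q:main} in full. It leaves out the hierarchies of types II and III, which start at limits of Suslin cardinals of uncountable cofinality. In such a hierarchy, Theorem~\ref{thm:step} reduces the remaining cases to the goodness of one pointclass, which we have not been able to prove.

Section~\ref{sec:prelim} recalls the facts that we treat as black boxes. Section~\ref{sec:games} proves closure under unions and builds a substitute for the Martin tree. Section~\ref{sec:delta} proves the strong partition property. Section~\ref{sec:next} contains the induction step, and Section~\ref{sec:base} starts the induction.

\section{Background and preliminaries}
\label{sec:prelim}

\subsection{Pointclasses and measures}

All pointclasses are boldface. $S(\lambda)$ is the class of $\lambda$-Suslin sets. A measure is an ultrafilter; it is automatically countably complete. Its ultrapower map is $j_\mu$.

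\begin{definition}
A \emph{level} is a nonselfdual pointclass $\G$ with the scale property, closed under $\forall^{\R}$ and countable unions, such that $\delta=\kappa^+$ and $\Gc=S(\kappa)$ for a cardinal $\kappa$ of cofinality $\omega$.
\end{definition}

The following is standard (cf.\ \cite{kechris,jhandbook}). $\boldpi{1}$ is a level with $\kappa=\omega$. If $\La$ is a base, then $\forall^{\R}(\bigcup_\omega\La)$ is a level, and its $\kappa$ is the supremum of the lengths of the prewellorderings in $\La$. If $\G$ is a level, then $\exists^{\R}\G=S(\delta)$, and $\G'=\forall^{\R}\exists^{\R}\G$ is a level. We write $\D',\delta',\kappa'$ for the objects attached to $\G'$. We have $\delta<\kappa'$.

Fix a level $\G$ and a regular $\G$-scale $(\varphi_n)_{n<\omega}$ on a complete $\G$ set. Let $P$ be the set of $a$ with $\varphi_0(a)<\kappa$, and put $|a|=\varphi_0(a)$. On $P$ the norms form a scale, their relations are in $\D$, and their values are bounded in $\delta$.

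Clubs are clubs in $\delta$. A normal function is an increasing continuous map from $\delta$ to $\delta$. $\Lim$ is the set of nonzero limit ordinals below $\delta$. We use the following facts (cf.\ \cite{mos}, \cite[Section 2]{jhandbook}, \cite{chan}).
\begin{enumerate}
\item[(F1)] $\delta$ is regular. $\D$ is closed under unions and intersections of length less than $\delta$ (Martin).
\item[(F2)] (Kunen-Martin) A $\lambda$-Suslin wellfounded relation has rank less than $\lambda^+$.
\item[(F3)] (Coding lemma) If $A_\xi\subseteq\R$ is nonempty for each $\xi<\kappa$, there is a $\Gc$ subset of $\{(a,x):a\in P,\ x\in A_{|a|}\}$ in which $|a|$ takes every value below $\kappa$.
\item[(F4)] (Kunen) Every countably complete filter on an ordinal $\lambda<\Theta$ extends to a measure. Consequently, let $\mathcal{A}$ be a family of subsets of $B\subseteq\lambda$ which meets every measure containing $B$. Then $B$ is a countable union of members of $\mathcal{A}$.
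\item[(F5)] (Martin) Let $\lambda\le\delta$. Suppose that each real $x$ is assigned a partial function $f_x$ from $\omega\cdot\lambda$ to $\delta$ so that:
\begin{itemize}
\item every total function is some $f_x$;
\item each set $\{x:f_x(\zeta)=\gamma\}$ is in $\D$;
\item $f_x(\zeta)$ is bounded on every $\Gc$ set of reals $x$ on which it is defined.
\end{itemize}
Then $\delta\to(\delta)^\lambda$. Moreover, if a 2-coloring of the normal functions $E$ depends only on $E\res(\Lim\cap\omega\cdot\lambda)$, then it is constant on the normal functions into some club.
\end{enumerate}
The last sentence is the club version of the partition property, applied to the function $\zeta\mapsto E(\omega\cdot(\zeta+1))$, which is of the correct type.

\subsection{The Martin-Solovay construction}
\label{sec:ms}

By Martin-Woodin \cite{mw}, if $\lambda$ is less than some Suslin cardinal, then every tree $S$ on $\omega\times\lambda$ is weakly homogeneous. So there is a sequence $\vec\mu=(\mu_k)_{k<\omega}$ of measures on the sets $\lambda^n$, $n\ge1$, such that whenever $S_w$ is illfounded, some countably complete tower from $\vec\mu$ concentrates on $S_w$. We call $\vec\mu$ a \emph{system} for $S$.

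Say that ordinals $(\beta_k)_{k<\omega}$ \emph{rank $S_w$ along $\vec\mu$} if $\beta_l<j_{k,l}(\beta_k)$ whenever $\mu_l$ concentrates on $S_w$ and properly extends $\mu_k$. Here $j_{k,l}$ is the factor map. Each of these conditions involves only finitely many digits of $w$. If $\vec\mu$ is a system for $S$ and such ordinals exist, then $S_w$ is wellfounded. Conversely, if every nonempty node of $S_w$ has rank less than $\alpha$, where $\alpha>0$, then the rank function gives such ordinals with $\beta_k<j_{\mu_k}(\alpha)$.

\subsection{Good levels}

Let $I$ be a wellorderable set. A \emph{$\D$-family} on $I$ is a family $(X_x)_{x\in\R}$ of subsets of $I$ such that $\{x:t\in X_x\}\in\D$ for each $t\in I$. A subclass of $\Pow(I)$ is \emph{$\D$-coded} if it is contained in a $\D$-family. Functions are identified with their graphs.

The countable unions of members of a $\D$-coded class form a $\D$-coded class. By (F1), we also obtain a $\D$-family whenever ``$t\in X_x$'' is defined from $\D$-families and fixed relations by Boolean operations and quantifiers over sets of size at most $\kappa$. The ranges of the quantifiers may depend on $t$, but not on $x$.

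If $\mu$ is a measure on $I$, say that $\D$ is \emph{closed under $\mu$} if
\[
\{y: y\in D_t\text{ for $\mu$-a.e.\ }t\}\in\D
\]
for every family $(D_t)_{t\in I}$ of sets in $\D$.

\begin{definition}\label{def:good}
The level $\G$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] $\Pow(\kappa)$ is $\D$-coded;
\item[(G2)] $\D$ is closed under every measure on $\kappa$;
\item[(G3)] there are at most $\kappa$ measures on $\kappa$.
\end{enumerate}
\end{definition}

$\boldpi{1}$ is good, since every measure on $\omega$ is principal.

\begin{lemma}\label{lem:ult}
Suppose $\omega\le\lambda<\delta$, $\Pow(\lambda)$ is $\D$-coded, and $\D$ is closed under the measure $\mu$ on $\lambda$. Then $j_\mu(\gamma)<\delta$ for all $\gamma<\lambda^+$.
\end{lemma}
\begin{proof}
The set of codes of functions from $\lambda$ to $\lambda$ is in $\D$, and so is their ordering modulo $\mu$. Hence $j_\mu(\lambda)<\delta$. An injection of $\gamma$ into $\lambda$ gives an injection of $j_\mu(\gamma)$ into $j_\mu(\lambda)$.
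\end{proof}

\section{Two games with ordinal moves}
\label{sec:games}

In Sections \ref{sec:games}--\ref{sec:next}, $\G$ is a good level.

In a \emph{closed game}, the moves come from a wellordered set. Player II builds countably many $\omega$-sequences, interleaved by a fixed schedule, and loses just in case one of his obligations is violated at a finite stage. Such a game is determined, and the winner has a canonical winning strategy. The first game is essentially that of Becker-Kechris \cite{bk}.

\begin{lemma}\label{lem:bk}
Let $(B_\xi)_{\xi<\kappa}$ be sets in $\Gc$. There are closed games $(G_\xi)_{\xi<\kappa}$ with moves in $\kappa$, in which II builds, among other things, a real $y$, such that:
\begin{enumerate}
\item if $y\in B_\xi$, then II has a winning strategy in $G_\xi$ which always builds $y$;
\item for each $\xi$, I has a sequence of moves against which II can win only by building a member of $B_\xi$.
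\end{enumerate}
\end{lemma}
\begin{proof}
Apply (F3) to indices in a universal set. We get a $\Gc$ set $B\subseteq P\times\R$ such that $y\in B_\xi$ iff $(a,y)\in B$ for some $a$ with $|a|=\xi$. Let $T$ be the tree of all $(a\res n,\varphi_0(a),\dots,\varphi_{n-1}(a))$ with $a\in P$. It has size $\kappa$.

In $G_\xi$, I plays nodes $t_1\subset t_2\subset\cdots$ of $T$, where $t_n$ has length $n$ and first ordinal $\xi$. II builds reals $y,a_0,a_1,\dots$, and for $n\ge1$ he starts on $a_n$ after seeing $t_n$. His obligations are:
\begin{itemize}
\item $(a_0,y)\in B$ and $|a_0|=|a_1|$;
\item to build a branch of $T$ over $a_0$ with first ordinal $\xi$;
\item for $n\ge1$, $a_n$ begins with the digits of $t_n$, and $a_n,a_{n+1}$ are members of $P$ whose first $n$ norms agree.
\end{itemize}
He must witness each $\Gc$ assertion here by a branch through a tree on $\kappa$ fixed in advance. He starts on that branch once the reals in the assertion have been started.

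Let $y\in B_\xi$. By DC, II can defeat any given strategy of I while building $y$: he takes for $a_n$ a member of $P$ that realizes $t_n$. Determinacy gives (1). For (2), let I play the nodes of some $a\in P$ with $|a|=\xi$. If II wins, then $a_n\to a$ and each norm is eventually constant along $(a_n)$. So $\xi=|a|\le|a_1|=|a_0|\le\xi$, and $y\in B_\xi$.
\end{proof}

\begin{theorem}\label{thm:km}
$\G$ is closed under unions of length less than $\delta$.
\end{theorem}
\begin{proof}
Let $B_\xi\in\Gc$ for $\xi<\kappa$. Since winning strategies can be chosen canonically, $y\in\bigcap_\xi B_\xi$ iff there is a sequence $(\sigma_\xi)_{\xi<\kappa}$ such that $\sigma_\xi$ wins $G_\xi$ for II and builds $y$. The sequence is essentially a subset of $\kappa$, and the requirement concerns only finite positions. By (G1) and (F1), the requirement is a $\D$ relation between $y$ and a code of the sequence. So $\bigcap_\xi B_\xi\in\exists^{\R}\D\subseteq\Gc$.
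\end{proof}

For $\alpha<\delta$, let
\[
s(\alpha)=\sup\{j_\mu(\alpha):\mu\text{ is a measure on }\kappa\}.
\]
By Lemma~\ref{lem:ult} and (G3), $s(\alpha)<\delta$. The next lemma takes the place of the Martin tree of \cite{jdelta5,jhandbook}.

\begin{lemma}\label{lem:martin}\leavevmode
\begin{enumerate}
\item There is a $\D$-family $(R_\tau)_{\tau\in\R}$ of partial functions into $\delta$, with arguments $(\alpha,t)$ where $\kappa\le\alpha<\delta$ and $t\in s(\alpha)^{<\omega}$, which has the following property. For every $h:\delta\to\delta$ there is $\tau$ such that for all such $\alpha$, every ordinal $\le h(\alpha)$ is a value of $R_\tau(\alpha,\cdot)$.
\item There is a $\D$-coded class of clubs contained in $\Lim$ such that every club contains one of them.
\item If $\mathcal{C}_\eta$ is a nonempty set of clubs for each $\eta<\kappa$, then some club is contained in a member of every $\mathcal{C}_\eta$.
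\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be a tree on $\omega\times\kappa$ that projects to a complete $\Gc$ set. By (F1), the set of $w$ for which $S_w$ has rank at most a given $\gamma<\delta$ is in $\D$. So the ranks of the wellfounded $S_w$ are unbounded in $\delta$. For $u\in S$ let $S^u=\{v:u^\frown v\in S\}$. Every $\alpha<\delta$ is then the rank of some $S^u_w$.

By (G3), list the nodes of $S$ and the measures on the sets $\kappa^n$ in a sequence of length $\kappa$. A real $c$ with all $(c)_k\in P$ names an $\omega$-sequence of these objects. By (F3) there is a $\Gc$ set $Z$ of such reals, each naming a sequence $(u,\mu_0,\mu_1,\dots)$ in which $\vec\mu$ is a system for $S^u$, such that every $u\in S$ occurs. Let $Y$ be the set of $(w,c)$ such that $c\in Z$ and $S^u_w$ is wellfounded, where $u$ is named by $c$. Let $\|w,c\|$ be the rank of $S^u_w$. By (F2), with nodes coded by members of $P$, this rank is bounded on every analytic subset of $Y$.

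Given $h$, consider the Solovay game in which I plays $(w,c)$ and II plays $w'$. II wins iff $(w,c)\notin Y$, or $S_{w'}$ is wellfounded of rank at least $h(\|w,c\|)$. By boundedness I has no winning strategy. So II has one.

For any strategy $\tau$ for II in this game and any $\alpha\in[\kappa,\delta)$, define a closed game $G(\tau,\alpha)$. In it II builds reals $w,c$ together with:
\begin{itemize}
\item[(a)] a branch through a fixed tree on $\kappa$ witnessing $c\in Z$;
\item[(b)] ordinals $\xi_k<\kappa$ and, once $\xi_k$ is played, a run that builds $(c)_k$ in the game given by Lemma~\ref{lem:bk} for $\{a\in P:|a|=\xi_k\}$;
\item[(c)] ordinals below $s(\alpha)$ that rank $S^u_w$ along $\vec\mu$, where the objects with indices $\xi_0,\xi_1,\dots$ are required to be a node $u$ followed by measures $\vec\mu$;
\item[(d)] a branch of $S_{\tau(w,c)}$, one ordinal in each round.
\end{itemize}
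Player I moves only in the runs in (b). We regard positions as members of $s(\alpha)^{<\omega}$. Let $R_\tau(\alpha,t)$ be the usual rank of a position $t$ at the start of a round, at which II has not yet lost. That is, $R_\tau(\alpha,t)\le\gamma$ iff I has a move after which every reply either loses or leads to a position of rank less than $\gamma$. By (F1) and induction on $\gamma$, this is a $\D$-family.

Now let $\tau$ win the Solovay game for $h$. Then I wins $G(\tau,\alpha)$. Otherwise he could use the sequences of Lemma~\ref{lem:bk}(2) against a winning strategy of II. In the resulting run $|(c)_k|=\xi_k$ for all $k$. By (a) and (c) we get $(w,c)\in Y$, which contradicts (d). So $R_\tau(\alpha,\emptyset)$ is defined.

Take $(w,c)\in Y$ with $\|w,c\|=\alpha$. By Lemma~\ref{lem:bk}(1) and Section~\ref{sec:ms}, II can build this pair and meet (a)--(c) forever. If he does so and has reached the node $v$ in (d), then by induction the rank of the position is undefined or at least the rank of $v$ in $S_{\tau(w,c)}$. Hence $R_\tau(\alpha,\emptyset)\ge h(\alpha)$. The ranks of positions form an initial segment of the ordinals, so (1) holds.

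For (2), use the sets
\[
\{\gamma\in\Lim:\gamma>\kappa\text{ and }R_\tau(\alpha,\emptyset)<\gamma\text{ for all }\alpha\in[\kappa,\gamma)\},
\]
where $\tau$ wins the Solovay game for the next element function of a club.

For (3), use (F3) to get a $\Gc$ set $Z'$ of such strategies which for each $\eta$ contains a strategy for a member of $\mathcal{C}_\eta$. For each $(w,c)\in Y$, the ranks of the trees $S_{\tau(w,c)}$ with $\tau\in Z'$ are bounded, by (F2). Let $f(\alpha)$ be the least bound that works for some $(w,c)$ with $\|w,c\|=\alpha$. The limit ordinals closed under $f$ form the required club.
\end{proof}

\begin{lemma}\label{lem:partition}
Let $\lambda$ be $\kappa$ or $\delta$, and suppose $\Pow(\lambda)$ is $\D$-coded. Then the hypothesis of \textup{(F5)} holds for $\lambda$.
\end{lemma}
\begin{proof}
Let $x$ code a sequence $(\prec_\zeta)_{\zeta<\omega\cdot\lambda}$, where $\prec_\zeta$ is a binary relation on $s(\kappa+\zeta)^{<\omega}$. If $\prec_\zeta$ is wellfounded, let $f_x(\zeta)$ be the supremum of the ranks of its points. Each set $\{x:f_x(\zeta)=\gamma\}$ is in $\D$ by (F1), and boundedness follows from (F2). Given a total function $f$, take $\tau$ from Lemma~\ref{lem:martin}(1) for some $h$ with $h(\kappa+\zeta)=f(\zeta)$. Put $t\prec_\zeta t'$ iff $R_\tau(\kappa+\zeta,t)<R_\tau(\kappa+\zeta,t')\le f(\zeta)$. Then $f_x=f$ for any code $x$ of this sequence.
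\end{proof}

In particular, the functions from $\kappa$ to $\delta$ are $\D$-coded and $\delta\to(\delta)^\kappa$. With Lemma~\ref{lem:martin}(3), it follows that the $\omega$-club filter on $\delta$ is a $\delta$-complete measure.

\section{The measures on $\delta$}
\label{sec:delta}

\subsection{Operators}

Without choice, an iterated ultrapower need not be a single ultrapower. We therefore work with a more general notion.

\begin{definition}
An \emph{operator} $K$ consists of an ordinal $K(\delta)$ and a relation $K(X)\subseteq K(\delta)^n$ for each $X\subseteq\delta^n$, such that for any countably many relations $X_m$, the structures $(\delta;<,X_0,X_1,\dots)$ and $(K(\delta);<,K(X_0),K(X_1),\dots)$ satisfy the same sentences of $\mathcal{L}_{\omega_1\omega}$.
\end{definition}

We call this property \emph{transfer}. It lets us apply $K$ to functions and to sets of finite sequences. It implies that $K$ commutes with countable unions, and that $K(\alpha)$ is an ordinal $\ge\alpha$ for each $\alpha<\delta$.

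If $\mu$ is a measure on a wellorderable set and the $K_\xi$ are operators, their ultraproduct $K=\prod_\mu K_\xi$ is defined by $K(X)=\prod_\xi K_\xi(X)/\mu$. We identify $\prod_\xi K_\xi(\delta)/\mu$ with its order type. This is an operator, since least witnesses can be chosen and $\mu$ is countably complete. We write $j_\mu K$ if every $K_\xi$ is $K$, and $j_\mu$ if $K$ is the identity.

Let $\mathcal{J}_0$ consist of the identity operator. Let $\mathcal{J}_{n+1}$ consist of the ultraproducts of members of $\mathcal{J}_n$ by measures on $\kappa$, and let $\mathcal{J}=\bigcup_n\mathcal{J}_n$. By countable completeness, $\mathcal{J}$ is closed under these ultraproducts. Given an enumeration of $\mathcal{J}_n$ in length $\kappa$, a member of $\mathcal{J}_{n+1}$ is determined by $\mu$ and an ordinal below $j_\mu(\kappa)$. So by Lemma~\ref{lem:ult} and (G3) we may fix an enumeration $(J_i)_{i<\kappa}$ of $\mathcal{J}$. By induction on $n$, every $J\in\mathcal{J}$ satisfies $J(\gamma)<\delta$ for $\gamma<\delta$ and $J(\delta)=\delta$. By (G2), it takes $\D$-families to $\D$-families.

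For $X\subseteq\delta^n$ and an operator $K$, put
\[
X^*=\{(i,c):i<\kappa,\ c\in J_i(X)\},\qquad X^K=K(X^*).
\]
For $i<K(\kappa)$, the \emph{fiber} $K^i$ is given by $K^i(X)=\{c:(i,c)\in X^K\}$. By transfer it is an operator, and $K^i(\delta)=K(\delta)$. The fibers of an ultraproduct are the ultraproducts of fibers. Hence $\mathcal{J}$ is closed under taking fibers.

A \emph{point} of $K$ is a pair $(i,c)\in K(\kappa)\times K(\delta)$. We call $i$ its index and $c$ its ordinal. The set of points of the identity is $\Omega=\kappa\times\delta$. A normal function $E$ acts on points, and coordinatewise on finite tuples of points, by
\[
E\cdot(i,c)=(i,K^i(E)(c)).
\]
By transfer, the action respects composition and does not decrease ordinals. Also $E\cdot X^K=E[X]^K$, and the action of $E$ on $X^K$ depends only on $E\res X$.

\subsection{Generic points}

For an operator $M$, let $g(M)$ be the intersection of the sets $M(C)$ over all clubs $C$. A point $(i,c)$ of $K$ is \emph{generic} if $c\in g(K^i)$. Every normal function fixes every generic point, because its fixed points form a club.

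We consider partial functions $H(\vec p,\eta)$ into $\delta$, where $\vec p=((i_k,c_k))_{k<n}\in\Omega^n$ and $\eta<\kappa$. Let $\mathcal{H}$ be the least class of these which contains the functions $c_k$ and all $f(\eta)$ for $f:\kappa\to\delta$, and which is closed under forming
\[
H=J_{i_k}(R_\tau)(c_k,\langle H_1,\dots,H_r\rangle).
\]
Here $H$ is defined only where its value exceeds those of $H_1,\dots,H_r$. A member of $\mathcal{H}$ is given by a term and finitely many reals, and the statement $H(\vec p,\eta)=\gamma$ quantifies only over intermediate values below $\gamma$. So $\mathcal{H}$ is $\D$-coded.

\begin{lemma}\label{lem:generate}
Let $K$ be any operator and $\gamma<K(\delta)$. Then $\gamma=K(H)(\vec g,\eta)$ for some $H\in\mathcal{H}$, some $\eta<K(\kappa)$, and some tuple $\vec g$ of generic points of $K$ whose ordinals are at most $\gamma$.
\end{lemma}
\begin{proof}
We first show that generic points are cofinal below certain ordinals.

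\begin{claim}\label{claim:lift}
If $(i,b)$ is generic and $\gamma<K^i(s)(b)$, then there is a generic point $(i',u)$ with $\gamma<u\le K^i(s)(b)$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:lift}]
For $(i,b),(i',u)\in\Omega$, write $(i,b)\lhd(i',u)$ if for all $X\subseteq\delta$, $b\in J_i(X)$ implies $u\in J_{i'}(X)$. Whenever $\gamma<J_i(s)(b)$, there is $(i',u)\rhd(i,b)$ with $\gamma<u\le J_i(s)(b)$. If $J_i$ is the identity, take $J_{i'}=j_\mu$ and $u=j_\mu(b)$ for a suitable $\mu$. If $J_i$ is an ultraproduct, choose least witnesses in the factors and take their ultraproduct. Now transfer this statement by $K$, with $\lhd$ as a predicate. For each club $C$, the set $C^*$ is closed upward under $\lhd$, so $C^K$ is closed upward under $K(\lhd)$.
\end{proof}

We argue by induction on $\gamma$. We may assume that $\gamma$ is not the ordinal of a generic point. If some generic point has ordinal above $\gamma$, let $(i,u)$ be one with $u$ least. Otherwise let $i$ be arbitrary.

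Suppose $K^i(C)\cap(\gamma+1)$ is empty for some club $C$. Then $\gamma<K(\gamma_0)$, where $\gamma_0=\sup_{J\in\mathcal{J}}J(\min C)<\delta$. So $\gamma=K(f)(\eta)$ for a surjection $f:\kappa\to\gamma_0$ and some $\eta<K(\kappa)$.

Otherwise each $K^i(C)\cap(\gamma+1)$ has a largest element, since $K^i(C)$ is closed. Choose $C$ for which this element $b$ is least. Every subclub of $C$ gives the same $b$. So $(i,b)$ is generic, and $b<\gamma$. Let $\tau$ be given by Lemma~\ref{lem:martin}(1) for the next element function of $C$. By transfer,
\[
\gamma=K^i(R_\tau)(b,\langle\gamma_1,\dots,\gamma_r\rangle)\quad\text{for some }\gamma_1,\dots,\gamma_r<K^i(s)(b).
\]
If $\gamma<K^i(s)(b)$, then by Claim~\ref{claim:lift}, $u$ exists and $u\le K^i(s)(b)$. But $(i,u)$ is generic, so $u$ is closed under $K^i(s)$, a contradiction. Hence every $\gamma_l$ is less than $\gamma$. Apply the induction hypothesis to the $\gamma_l$, concatenate the tuples, and merge the parameters by a pairing function on $\kappa$.
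\end{proof}

Applying the lemma to the operator $j_\mu K$ gives the form that we use.

\begin{corollary}\label{cor:generate}
Let $K$ be an operator, $\mu$ a measure on an ordinal $\lambda$, and $r:\lambda\to K(\delta)$. There are $H\in\mathcal{H}$, tuples $\vec p(\xi)$ of points of $K$, and ordinals $\eta(\xi)<K(\kappa)$ such that:
\begin{enumerate}
\item for a.e.\ $\xi$, $r(\xi)=K(H)(\vec p(\xi),\eta(\xi))$ and the ordinals of $\vec p(\xi)$ are at most $r(\xi)$;
\item for each club $C$, for a.e.\ $\xi$, $\vec p(\xi)$ is a tuple from $C^K$.
\end{enumerate}
\end{corollary}

\subsection{Types}

Put $\rho=\omega\cdot\kappa$.

\begin{lemma}\label{lem:cover}
Let $M_1,\dots,M_r$ be operators, $\gamma<\delta$, and $d_l\in M_l(\Lim\cap\gamma)$. There are a normal $E$ and $e_l\in M_l(\Lim\cap\rho)$ such that $d_l=M_l(E)(e_l)$ for all $l$.
\end{lemma}
\begin{proof}
Write $\gamma$ as an increasing union of sets $X_m$, $m<\omega$, each of size less than $\kappa$. Call $\alpha\in\Lim\cap\gamma$ \emph{exceptional} if no $X_m\cap\alpha$ is cofinal in $\alpha$. Let $A_m$ be the set of $\alpha\in\Lim\cap X_m$ such that $\alpha$ is exceptional or $X_m\cap\alpha$ is cofinal in $\alpha$. These sets increase to $\Lim\cap\gamma$. So we can fix $m$ with $d_l\in M_l(A_m)$ for all $l$.

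Let $D$ be the closure of the set consisting of the exceptional members of $A_m$ and the ordinals $\beta+\omega$ for $\beta\in X_m$. Then $A_m\subseteq D$ and $\ot(D)<\kappa$. Let $D^+$ be $D$ together with all larger members of $\Lim$. Each isolated point $\alpha$ of $D^+$ has a canonical cofinal $\omega$-sequence. This is clear if $\alpha$ has the form $\beta+\omega$, and if $\alpha$ is exceptional we use the ordinals $\sup(X_k\cap\alpha)$. Inserting tails of these sequences gives a club whose set of limit points is $D^+$. Its enumeration $E$ satisfies $A_m\subseteq E[\Lim\cap\rho]$. Now apply transfer.
\end{proof}

Let $\vec p$ be a tuple from $\Lim^K$. Its \emph{type} is the filter
\[
W_{\vec p}=\{A:\text{for some club $C$, }E\cdot\vec p\in A\text{ for all normal $E$ into }C\}
\]
on the set of tuples of points of $K$. Clearly $W_{\vec p}\subseteq W_{E\cdot\vec p}$.

\begin{definition}
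An operator $K$ is \emph{tame} if $K(\kappa)<\delta$ and there is a set $\mathcal{T}$ of at most $\kappa$ tuples from $\Lim^K$ such that:
\begin{enumerate}
\item $W_{\vec e}$ is an ultrafilter for each $\vec e\in\mathcal{T}$;
\item every tuple from $\Lim^K$ is $E\cdot\vec e$ for some normal $E$ and some $\vec e\in\mathcal{T}$.
\end{enumerate}
\end{definition}

A tame operator has at most $\kappa$ types, and $W_{E\cdot\vec p}=W_{\vec p}$ always holds for it. The identity is tame. Indeed, let $\mathcal{T}$ consist of the tuples from $(\Lim\cap\rho)^*$, and use $\delta\to(\delta)^\kappa$ and Lemma~\ref{lem:cover}.

\begin{lemma}\label{lem:ramsey}
Let $K$ be tame, and let $A_\eta$ be a set of tuples of points of $K$ for each $\eta<\kappa$. There is a club $C\subseteq\Lim$ such that for all tuples $\vec p$ from $C^K$ and all $\eta$, $\vec p\in A_\eta$ iff $A_\eta\in W_{\vec p}$.
\end{lemma}
\begin{proof}
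By Lemma~\ref{lem:martin}(3) there is a club $C_0$ such that for all $\vec e\in\mathcal{T}$, all $\eta$ and all normal $E$ into $C_0$, $E\cdot\vec e\in A_\eta$ iff $A_\eta\in W_{\vec e}$. Let $E_0$ enumerate $C_0$, and let $C=E_0[\Lim]$. Every tuple from $C^K$ has the form $(E_0\circ E)\cdot\vec e$ with $\vec e\in\mathcal{T}$.
\end{proof}

Let $K$ be tame, $H\in\mathcal{H}$, $C\subseteq\Lim$, and let $b$ be a set of pairs consisting of a type and an ordinal below $K(\kappa)$. Define $X_K(H,C,b)$ to be the set of $\xi$ such that $\xi=K(H)(\vec p,\eta)$ for some tuple $\vec p$ from $C^K$ with ordinals at most $\xi$, and some $\eta$ with $(W_{\vec p},\eta)\in b$.

\begin{lemma}\label{lem:basis}
Let $K$ be tame and let $\mu$ be a measure on $K(\delta)$. Apply Corollary~\ref{cor:generate} to the identity function. Let $\mu_1$ and $\mu_0$ be the images of $\mu$ under $\xi\mapsto(\vec p(\xi),\eta(\xi))$ and $\xi\mapsto(W_{\vec p(\xi)},\eta(\xi))$. Then $\mu_0$ determines $\mu_1$. The sets $X_K(H,C,b)$, for clubs $C\subseteq\Lim$ and $b\in\mu_0$, form a filter base for $\mu$.
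\end{lemma}
\begin{proof}
These sets belong to $\mu$ by Corollary~\ref{cor:generate}. Given a set $A$ of pairs $(\vec p,\eta)$, let $b$ be the set of $(W,\eta)$ such that $\{\vec p:(\vec p,\eta)\in A\}\in W$. By Lemma~\ref{lem:ramsey} there is a club $C$ such that for $\vec p$ from $C^K$, $(\vec p,\eta)\in A$ iff $(W_{\vec p},\eta)\in b$. Thus $A\in\mu_1$ iff $b\in\mu_0$. If $A$ is the preimage under $K(H)$ of a set $B\in\mu$, then $b\in\mu_0$ and $X_K(H,C,b)\subseteq B$.
\end{proof}

\begin{theorem}\label{thm:strong}
$\Pow(\delta)$ is $\D$-coded, and $\delta\to(\delta)^\delta$.
\end{theorem}
\begin{proof}
Let $K$ be the identity. By Lemma~\ref{lem:basis} and (F4), every subset of $\delta$ is a countable union of sets $X_K(H,C,b)$ with $C$ in the class of Lemma~\ref{lem:martin}(2). The objects $H$, $C^*$ and $b$ range over $\D$-coded classes. The definition of ``$\xi\in X_K(H,C,b)$'' quantifies over at most $\kappa$ pairs $(\vec p,\eta)$. So $\Pow(\delta)$ is $\D$-coded. Apply Lemma~\ref{lem:partition} and (F5).
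\end{proof}

\section{The measures on $j_\nu(\delta)$}
\label{sec:next}

Our aim is to show that $j_\nu$ is tame for every measure $\nu$ on $\delta$. Let $\mathcal{K}$ be the class of ultraproducts of members of $\mathcal{J}$ by measures on $\delta$. These are exactly the fibers of the operators $j_\nu$. The class $\mathcal{K}$ contains each $j_\nu$, and it is closed under taking fibers because $\mathcal{J}$ is.

\begin{lemma}\label{lem:small}
If $M\in\mathcal{K}$, then $M(\gamma)<\delta$ for all $\gamma<\delta$, and $|g(M)|\le\kappa$.
\end{lemma}
\begin{proof}
Let $M$ be a fiber of $j_\nu$. Take $H,\vec p(\xi),\eta(\xi),\nu_0$ from Lemma~\ref{lem:basis} for $\nu$ and the identity operator. Given $f:\delta\to\kappa$, apply Lemma~\ref{lem:ramsey} to the sets $\{\vec p:f(H(\vec p,\eta))=\zeta\}$. We see that on a set in $\nu$, $f(\xi)$ depends only on $(W_{\vec p(\xi)},\eta(\xi))$. So $j_\nu(\kappa)=j_{\nu_0}(\kappa)<\delta$. Hence $j_\nu(\gamma)<\delta$ for all $\gamma<\delta$, and $M(\gamma)\le j_\nu(\sup_{J\in\mathcal{J}}J(\gamma))<\delta$.

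A generic point of $j_\nu$ is represented by a function $q:\delta\to\Omega$ such that for each club $C$, $q(\xi)\in C^*$ a.e. Assign to it the class modulo $\nu$ of the function
\[
\xi\mapsto W_{\vec p(\xi)^\frown q(\xi)}.
\]
There are at most $|j_\nu(\kappa)|=\kappa$ such classes. Suppose $q$ and $q'$ receive the same class. Apply Lemma~\ref{lem:ramsey} to the sets $A_\eta$ of all tuples of the form $\vec p^{\,\frown}q(H(\vec p,\eta))$. For a.e.\ $\xi$ the tuple $\vec p(\xi)^\frown q(\xi)$ is in $A_{\eta(\xi)}$, and hence so is $\vec p(\xi)^\frown q'(\xi)$. Thus $q'=q$ a.e. So $j_\nu$ has at most $\kappa$ generic points.
\end{proof}

The next lemma says that an arbitrary function carries a sufficiently thin part of an orbit into a single orbit. Its proof resembles the proof of remarkability for Silver indiscernibles. From here on, we extend partial functions by the value $0$ when convenient.

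\begin{lemma}\label{lem:compress}
Let $H_k:\Omega^{<\omega}\times\kappa\to\delta$ for $k<n$. There are a club $C$ and functions $\bar H_k$ such that for each normal $N$ into $C$ there is a normal $N^\dagger$ with the following property. If $\vec d$ is a tuple from $\Lim^*$, $\eta<\kappa$ and $H_k(N\cdot\vec d,\eta)\in\Lim$, then
\[
\bar H_k(\vec d,\eta)\in\Lim\quad\text{and}\quad H_k(N\cdot\vec d,\eta)=N^\dagger(\bar H_k(\vec d,\eta)).
\]
\end{lemma}
\begin{proof}
By absorbing $k$ into $\eta$, we may assume that there is one function $H$. Say that a club $D\subseteq\Lim$ is \emph{homogeneous} for a pair $(F,F')$ of functions if for tuples $\vec q,\vec p$ from $D^*$, the truth of $F(\vec q,\eta')<F'(\vec p,\eta)$ depends only on $W_{\vec q^{\,\frown}\vec p}$, the length of $\vec q$, and $\eta,\eta'$. Such clubs exist by Lemma~\ref{lem:ramsey}.

By Corollary~\ref{cor:generate} and (F4), there are functions $F_m$ and clubs $C_m$, $m<\omega$, such that $C_m$ is homogeneous for $(F_m,F_m)$ and $(F_m,H)$, and
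\[
\delta=\bigcup_{m<\omega}F_m[(C_m^*)^{<\omega}\times\kappa].
\]
Let $C_\omega\subseteq\bigcap_mC_m$ be a club which is homogeneous for all pairs $(F_m,F_{m'})$, and let $e$ enumerate it. Let $D$ be the club of additively indecomposable fixed points of $e$. Let $C\subseteq D$ be a club such that the part of $D$ between any two of its members has order type greater than $\rho+2$.

Let $N$ be normal into $C$. The \emph{block} of $\xi$ consists of the first $\rho+2$ members of $D$ starting from $N(\xi)$. The union of the blocks is a club. Let $E$ enumerate it. Then $N=E\circ w$, where $w(\xi)=(\rho+2)\cdot\xi$. Put
\[
X_E=\{F_m(E\cdot\vec q,\eta'):m<\omega,\ \vec q\text{ is a tuple from }\Lim^*,\ \eta'<\kappa\}.
\]
Let $\bar H(\vec d,\eta)$ be the order type of $X_E\cap H(E\cdot w\cdot\vec d,\eta)$. Since the action preserves types, homogeneity shows that this does not depend on $N$. Let $N^\dagger$ enumerate the closure of $X_E$ in $\delta$, followed by all larger ordinals if $X_E$ is bounded. Then $N^\dagger(\ot(X_E\cap\alpha))=\alpha$ for every limit point $\alpha<\delta$ of $X_E$. So the following claim finishes the proof.

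\begin{claim}\label{claim:cofinal}
Let $\vec p=N\cdot\vec d$, where $\vec d$ is from $\Lim^*$, and let $\beta<\alpha=H(\vec p,\eta)$. Then $X_E$ meets $[\beta,\alpha)$.
\end{claim}
\noindent\emph{Proof of Claim~\ref{claim:cofinal}.}
Write $\beta=F_m(\vec q,\eta')$ with $\vec q$ from $C_m^*$. By Lemma~\ref{lem:cover} there is a set $Y\subseteq\delta$ of order type $\rho$ such that $\vec q$ is a tuple from $(Y')^*$, where $Y'$ is the set of limit points of $Y$. Define a normal function $\pi$ into $C_\omega$ as follows. Let $\pi(0)=e(0)$. If $\zeta\in Y$, let $\pi(\zeta+1)$ be the next member of $\ran(E)$ after $\pi(\zeta)$. If $\zeta\notin Y$, let it be the next member of $C_\omega$. Then $\pi[Y']\subseteq E[\Lim]$. So
\[
\beta'=F_m(\pi\cdot\vec q,\eta')\in X_E.
\]

We check that $\pi$ fixes $N[\Lim]$ pointwise. Let $(\epsilon_\iota)_{\iota\le\rho+1}$ enumerate the block of some $\xi$, and put $o(\zeta)=\ot(Y\cap\zeta)$. By induction on $\zeta\le\epsilon_0$,
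\[
\pi(\zeta)\le e(\epsilon_{o(\zeta)}+\zeta)<\epsilon_{o(\zeta)+1}.
\]
The second inequality holds because $\epsilon_{o(\zeta)+1}$ is an indecomposable fixed point of $e$. It gives the successor step of the first when $\zeta\in Y$, and the other steps are immediate. Therefore $\pi(N(\xi))<N(\xi+1)$ for all $\xi$, and continuity gives the assertion.

It follows that $\pi\cdot\vec p=\vec p$. So $(\pi\cdot\vec q)^\frown\vec p$ and $\vec q^{\,\frown}\vec p$ have the same type, and $\beta'<\alpha$ by the homogeneity of $C_m$. Likewise, the tuples $(\pi^{l+1}\cdot\vec q)^\frown(\pi^l\cdot\vec q)$, $l<\omega$, all have the same type. If $\beta'<\beta$, the ordinals $F_m(\pi^l\cdot\vec q,\eta')$ would descend forever. Hence $\beta\le\beta'<\alpha$.
\end{proof}

\begin{lemma}\label{lem:tame}
For every measure $\nu$ on $\delta$, the operator $K=j_\nu$ is tame.
\end{lemma}
\begin{proof}
We have $K(\kappa)<\delta$ by Lemma~\ref{lem:small}. If $\vec p$ is a tuple from $\Lim^K$, then $E\cdot\vec p$ depends only on $E\res\Lim$. So $W_{\vec p}$ is an ultrafilter by Theorem~\ref{thm:strong}.

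Call a tuple $\vec p$ from $\Lim^K$ \emph{minimal} if $\vec p=E\cdot\vec q$, with $\vec q$ from $\Lim^K$, implies $\vec q=\vec p$. Every tuple from $\Lim^K$ is $E\cdot\vec q$ for a minimal $\vec q$: take the lexicographically least $\vec q$ from $\Lim^K$ of which it is an image. It remains to show that there are at most $\kappa$ minimal tuples.

Suppose that $(\vec p_\gamma)_{\gamma<\delta}$ are distinct minimal tuples. Below, ``almost all $\gamma$'' refers to the $\omega$-club measure, which is $\delta$-complete. For almost all $\gamma$ we have $\vec p_\gamma=((i_k,c_{k,\gamma}))_{k<n}$, with $n$ and the $i_k$ fixed. Put $L_k=K^{i_k}\in\mathcal{K}$. Apply Corollary~\ref{cor:generate} to $L_k$ and $\gamma\mapsto c_{k,\gamma}$. For almost all $\gamma$,
\begin{equation}\label{eq:rep}
c_{k,\gamma}=L_k(H_k)(\vec g_{k,\gamma},\eta_k),
\end{equation}
where $\vec g_{k,\gamma}$ is a tuple of points of $L_k$. Since $L_k(\kappa)<\delta$, we may take $\eta_k$ and the indices of these points to be independent of $\gamma$. So the tuples $\vec g_{k,\gamma}$, $k<n$, amount to finitely many ordinals $d_{l,\gamma}$ attached to fixed fibers $M_l\in\mathcal{K}$. Moreover,
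\begin{equation}\label{eq:gen}
\text{for each club $C$, }d_{l,\gamma}\in M_l(C)\text{ for almost all }\gamma.
\end{equation}

\begin{claim}\label{claim:dich}
For each $l$ and almost all $\gamma$, $d_{l,\gamma}<\delta$ or $d_{l,\gamma}\in g(M_l)$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:dich}]
We drop the subscript $l$, and put $d_\gamma=0$ where it is undefined. Color a normal function $E$ according to whether $d_{E(\omega)}\in M(E[\Lim])$. Let $D$ be a homogeneous club, and let $D'$ be its set of limit points. If the claim fails, then by \eqref{eq:gen} there is $\gamma\in D'$ of cofinality $\omega$ such that $d_\gamma\ge\delta$, $d_\gamma\in M(D')$, and $d_\gamma\notin M(D_1)$ for some club $D_1\subseteq D$.

Take normal functions $E_0,E_1$ into $D$ with $E_0(\omega)=E_1(\omega)=\gamma$, which go on to enumerate $D$ and $D_1$ respectively above $\gamma$. By Lemma~\ref{lem:small}, $d_\gamma\notin M(\gamma+1)$. So $d_\gamma\in M(E_0[\Lim])$ and $d_\gamma\notin M(E_1[\Lim])$. This contradicts homogeneity.
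\end{proof}

Let $C$ and $\bar H_k$ be given by Lemma~\ref{lem:compress} for the $H_k$, and let $E_C$ enumerate $C$. By \eqref{eq:gen}, for almost all $\gamma$ we have $d_{l,\gamma}=M_l(E_C)(d'_{l,\gamma})$ with $d'_{l,\gamma}\in M_l(\Lim)$. Apply Lemma~\ref{lem:cover} to those $d'_{l,\gamma}$ for which $d_{l,\gamma}<\delta$. By Claim~\ref{claim:dich}, the other $d_{l,\gamma}$ lie in $g(M_l)$, and so they are fixed by all normal functions. Hence for almost all $\gamma$ there are a normal $N$ into $C$ and ordinals
\[
e_l\in M_l(\Lim\cap\rho)\cup g(M_l)
\]
such that $d_{l,\gamma}=M_l(N)(e_l)$ for all $l$.

By Lemma~\ref{lem:small} there are at most $\kappa$ possible sequences $(e_l)$. So one sequence works for almost all $\gamma$. In other words, there are fixed tuples $\vec e_k$ from $\Lim^{L_k}$ such that for almost all $\gamma$, some normal $N$ into $C$ satisfies $\vec g_{k,\gamma}=N\cdot\vec e_k$ for all $k$. Put $q_k=L_k(\bar H_k)(\vec e_k,\eta_k)$ and $\vec q=((i_k,q_k))_{k<n}$.

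Fix such $\gamma$ and $N$, and transfer the conclusion of Lemma~\ref{lem:compress} by $L_k$. Since $c_{k,\gamma}\in L_k(\Lim)$, equation \eqref{eq:rep} gives
\[
q_k\in L_k(\Lim)\quad\text{and}\quad c_{k,\gamma}=L_k(N^\dagger)(q_k).
\]
Thus $\vec q$ is a tuple from $\Lim^K$ and $\vec p_\gamma=N^\dagger\cdot\vec q$. By minimality, $\vec p_\gamma=\vec q$. This holds for almost all $\gamma$, although the $\vec p_\gamma$ are distinct.
\end{proof}

We can now pass to the next level.

\begin{theorem}\label{thm:step}
If $\G$ is a good level, then so is $\G'$. The ordinals $j_\nu(\delta)$, for measures $\nu$ on $\delta$, form a cofinal subset of $\kappa'$.
\end{theorem}
\begin{proof}
Let $K$ be a tame operator such that $K(\delta)<\delta'$ and $K$ takes $\D'$-families to $\D'$-families. We draw three conclusions from Lemma~\ref{lem:basis}.

First, the sets $X_K(H,C,b)$ form a $\D'$-family, indexed by codes of $H$, $C$ and $b$. By (F4), $\Pow(K(\delta))$ is $\D'$-coded.

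Second, $\D'$ is closed under every measure $\mu$ on $K(\delta)$. Take $H$ and $\mu_0$ for $\mu$, and let $D_\xi\in\D'$ for $\xi<K(\delta)$. Then $y\in D_\xi$ for $\mu$-a.e.\ $\xi$ iff there are codes of $C$ and $b$ such that
\[
C\subseteq\Lim\text{ is a club},\quad b\in\mu_0,\quad\text{and}\quad y\in D_\xi\text{ for all }\xi\in X_K(H,C,b).
\]
The displayed relation is in $\D'$, by (F1) for $\G'$ and (G2) for $\G$. So the set of these $y$ is in $\exists^{\R}\D'$. The same holds for its complement, so it is in $\D'$.

Third, there are at most $\kappa'$ measures on $K(\delta)$. Indeed, $\mu$ is the image of $\mu_1$ under $K(H)$. So it is determined by $\mu_0$ and the ordinal that $K(H)$ represents modulo $\mu_1$. There are at most $\kappa$ choices of $\mu_0$. The ordinal is below $j_{\mu_1}(K(\delta))$, which is less than $\delta'$ by the first two conclusions and Lemma~\ref{lem:ult}.

Apply this to the identity. We find that $\D'$ is closed under each measure $\nu$ on $\delta$. Hence $j_\nu$ takes $\D'$-families to $\D'$-families, and $j_\nu(\delta)<\delta'$ by Lemma~\ref{lem:ult}. By Lemma~\ref{lem:tame}, the three conclusions hold for $K=j_\nu$.

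Let $S$ be a tree on $\omega\times\delta$ that projects to a complete $\exists^{\R}\G$ set. Since $\delta$ is regular, we may assume that the first ordinal of each node bounds the others. Then the nonempty nodes of a wellfounded $S_w$ have rank less than $\delta$. Let $(\nu_k)_{k<\omega}$ be a system for $S$, regarded as measures on $\delta$, and let $\lambda=\sup_kj_{\nu_k}(\delta)$. By Section~\ref{sec:ms}, the complement of $p[S]$ is $\lambda$-Suslin. So every set in the dual of $\G'$ is $\lambda$-Suslin, and $\kappa'\le\lambda$ by (F2). Therefore every subset of $\kappa'$ is a countable union of subsets of the $j_{\nu_k}(\delta)$, and every measure on $\kappa'$ concentrates on one of these ordinals. This proves (G1)--(G3) for $\G'$.

Finally, by a theorem of Martin, if $\delta\to(\delta)^\delta$ then $j_\nu(\delta)$ is a cardinal for every measure $\nu$ on $\delta$ (cf.\ \cite[Fact 5.2]{chan}). It has uncountable cofinality and is less than $\delta'$. So it is less than $\kappa'$.
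\end{proof}

\section{The first level of a hierarchy}
\label{sec:base}

The last lemma uses Martin's diagonal argument and Kunen's wellordering of measures (cf.\ \cite{jhandbook}).

\begin{lemma}\label{lem:base}
If $\La$ is a base, then $\G=\forall^{\R}(\bigcup_\omega\La)$ is good.
\end{lemma}
\begin{proof}
Since $\kappa$ has cofinality $\omega$, it suffices to consider the subsets of, and the measures on, a fixed $\lambda<\kappa$. Fix a norm $\|\cdot\|$ from $\R$ onto $\lambda$ whose prewellordering is in $\La$. By the coding lemma there is $D\in\La$ such that the sets $B_x=\{\|a\|:(x,a)\in D\}$ exhaust $\Pow(\lambda)$. This gives (G1).

Let $\mu$ be a measure on $\lambda$, and put $A_\mu=\{x:B_x\in\mu\}$. We show that $A_\mu\in\La$. Let $(f_y)_{y\in\R}$ be the usual listing of the Lipschitz functions. For $\xi<\lambda$ put
\[
v_\xi(y)=\{n:\xi\in B_{f_{(y)_n}(y)}\}.
\]
For each $y$, the set $\{v_\xi(y):\xi<\lambda\}$ is wellorderable, hence countable. The relation ``$v$ is not in this set'' belongs to $\La$, so it has a scale with norms in $\La$. Let $y\mapsto v(y)$ be its leftmost branch uniformization. Each set $\{y:n\in v(y)\}$ is defined from finitely many norms by real quantifiers, and so is in $\La$. If $A_\mu\notin\La$, then by Wadge's lemma there is $z$ such that for all $n$ and $y$,
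\[
n\in v(y)\quad\text{iff}\quad f_{(z)_n}(y)\in A_\mu.
\]
By countable completeness, $v(z)=v_\xi(z)$ for $\mu$-a.e.\ $\xi$. This is a contradiction.

If $D_\xi\in\D$ for $\xi<\lambda$, then $y\in D_\xi$ for $\mu$-a.e.\ $\xi$ iff there is $x\in A_\mu$ such that $y\in D_\xi$ for all $\xi\in B_x$. This is a $\Gc$ condition, and the same applies to its negation. So (G2) holds.

For a real $z$, let $m_\mu(z)$ be the least ordinal lying in every $B_x$ with $x\le_Tz$ and $x\in A_\mu$. If $\mu\neq\mu'$, then $m_\mu(z)\ne m_{\mu'}(z)$ on a cone. So comparison on a cone wellorders the measures on $\lambda$. Fix $A\in\La$. The set of $y$ such that $f_y^{-1}[A]=A_\mu$ for some $\mu$ is in $\La$, and so is the prewellordering induced on it. Hence fewer than $\kappa$ measures arise from $A$. Countably many sets $A$ account for all measures, which gives (G3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
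$\G_0$ is good by Lemma~\ref{lem:base} or by the remark after Definition~\ref{def:good}. By Theorem~\ref{thm:step}, every $\G_n$ is good and (4) holds. Theorems \ref{thm:km} and \ref{thm:strong} give (1) and (2). Item (3) follows from (G3) and Lemma~\ref{lem:ult}.
\end{proof}

In a scaled hierarchy of type II or III starting at the Suslin cardinal $\theta$, the pointclass $\forall^{\R}S(\theta)$ is a level. If it is good, the conclusions of Theorem~\ref{thm:main} hold for it and for all later levels of that hierarchy. Our argument does not reach it, because $\theta$ is a limit cardinal and so Lemma~\ref{lem:martin}(1) has no analog at $\theta$.

\begin{question}
Is every level good?
\end{question}

\end{document}
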